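\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,microtype}
\usepackage[dvipsnames]{xcolor}
\usepackage[margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\defn}[1]{\textcolor{Maroon}{\emph{#1}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\II}{\mathrm{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{\textbf{Queue-Number of 3-Stack Graphs\\ of Bounded Degree}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph has \defn{stack-number} (respectively, \defn{queue-number}) at most $k$ if its vertices can be ordered and its edges $k$-coloured so that no two edges of the same colour cross (respectively, nest). We prove that there are $N$-vertex graphs with maximum degree 3, stack-number 3, and queue-number $2^{\Omega((\log N)^{1/3}/\log\log N)}$. Thus no function of stack-number and maximum degree together bounds queue-number. This answers a question of Heath, Leighton and Rosenberg in a strong form, and neither 3 can be lowered. It follows that bounded twin-width does not imply bounded queue-number, even at maximum degree 3. We then prove that a graph containing every $N$-vertex graph with maximum degree 3, stack-number at most 3 and queue-number at most 6 has $N^{1+\Omega(1/\log\log N)}$ edges. This is more than is needed for any class with product structure.
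\end{abstract}

\section{Introduction}

Place the vertices of a graph $G$ in a linear order $\prec$. Two edges $vw$ and $xy$ \defn{cross} if $v\prec x\prec w\prec y$, and they \defn{nest} if $v\prec x\prec y\prec w$. A \defn{stack} is a set of edges no two of which cross, and a \defn{queue} is a set of edges no two of which nest. The \defn{stack-number} (respectively, \defn{queue-number}) of $G$ is the least $k$ such that, for some order, $E(G)$ is the union of $k$ stacks (respectively, queues). See \cite{HLR92,HR92,DW05} for background. The aim of this paper is to decide whether a graph of bounded maximum degree that has a layout in few stacks must also have a layout in few queues.

For minor-closed classes the situation is well understood. Bekos et al.~\cite{Bekos19} proved that planar graphs of bounded degree have bounded queue-number. Dujmovi\'c, Joret, Micek, Morin, Ueckerdt and Wood~\cite{DJMMUW20} removed the degree condition by showing that planar graphs have product structure\footnote{The \emph{strong product} $H\boxtimes P$ has vertex set $V(H)\times V(P)$, and distinct vertices are adjacent if they are equal or adjacent in each coordinate. A class has \emph{product structure} if each of its graphs is a subgraph of $H\boxtimes P$ for some path $P$ and some graph $H$ of bounded treewidth.}, and that product structure implies bounded queue-number. The current bound for planar graphs is 33~\cite{Pupyrev26}. In their work on clustered colouring, Dujmovi\'c, Esperet, Morin, Walczak and Wood~\cite{DEMWW22} proved that bounded-degree graphs excluding any fixed minor have product structure; see \cite{DHMW26} for a recent strengthening.

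Bounded degree by itself does not bound queue-number, as Wood~\cite{Wood08} showed, so some structural assumption is needed. Bounded stack-number is the natural candidate beyond excluded minors. It holds in every proper minor-closed class~\cite{Blankenship03}. It also holds for certain bounded-degree expanders, and those expanders have bounded queue-number too~\cite{DSW16}.

In 1992, Heath, Leighton and Rosenberg~\cite{HLR92} asked whether either parameter is bounded by a function of the other. Dujmovi\'c, Eppstein, Hickingbotham, Morin and Wood~\cite{DEHMW22} proved that queue-number does not bound stack-number. Their graphs have unbounded degree, and Eppstein et al.~\cite{EHMNSW24} later found examples with maximum degree 7. The other direction is posed as an open problem in \cite{DW05,EHMNSW24,KKPU25}. Dujmovi\'c and Wood~\cite{DW05} reduced it to graphs with stack-number 3, and Katheder, Kaufmann, Pupyrev and Ueckerdt~\cite{KKPU25} gave further equivalent forms.

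Our main result (Theorem~\ref{Main}) is that graphs with stack-number 3 and \emph{maximum degree 3} have unbounded queue-number. Both numbers are best possible, since graphs with stack-number at most 2 or maximum degree at most 2 are planar. Together with \cite{EHMNSW24}, this shows that stacks and queues are incomparable on graphs of bounded degree. Consequences for twin-width and mixed layouts are given in Corollaries~\ref{TwinWidth} and~\ref{Mixed}.

The degree bound excludes the usual tools. The lower bound in \cite{Wood08} is a counting argument, whereas there are only $2^{O(N)}$ unlabelled $N$-vertex graphs with stack-number 3. The Ramsey argument in \cite{DEHMW22} needs vertices of very large degree. Nor can a gap come from graphs whose treewidth is comparable to their stack-number, since treewidth $k$ and maximum degree $\Delta$ give queue-number $O(k\Delta)$~\cite{DMW05}.

Section~\ref{Orders} isolates an obstruction to queue layouts. Reflections of a circle are stacks, and we show that a vertex order that roughly keeps arcs together cannot turn a certain small set of reflections into few queues. Section~\ref{Degree} shows how to force an order to keep arcs together without using vertices of large degree. The same tool gives a lower bound for universal graphs (Theorem~\ref{Universal}), which separates bounded-degree graphs of small stack-number and queue-number from all classes with product structure.

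Several ideas are borrowed. Averaging entropy over scales is a standard device in fractal geometry; see Hochman and Shmerkin~\cite{HS12}. Lemma~\ref{Reflections} is the argument of Alon and Roichman~\cite{AR94} for cyclic groups. The random maps in Section~\ref{Shifts} are built one level at a time, in the manner of the iterated 2-lifts of Bilu and Linial~\cite{BL06}. The graph in Section~\ref{Stacks} is a variant of the tree-based subdivisions in \cite{DW05}.

\section{Orders and Reflections}
\label{Orders}

This section establishes the obstruction. Logarithms are binary, and $[m]:=\{0,1,\dots,m-1\}$. Throughout, $d\geq 200$ is an integer, $n:=2^d$, and $[n]$ is identified with $\Z_n$. An \defn{arc} of length $\ell$ is a set $a+[\ell]\subseteq\Z_n$. The \defn{position} of $a+u$ in this arc is $u$, for $u\in[\ell]$.

\subsection{Piecewise Increasing Maps}

A \defn{partial injection} on a set $V$ is an injective map $g$ from a subset of $V$ to $V$. Given a linear order $\prec$ on $V$, say that $g$ is \defn{$K$-increasing} if its domain has a $K$-colouring such that $g(x)\prec g(y)$ whenever $x\prec y$ and $x,y$ have the same colour. Colouring $x$ by the colours of $x$ and $g(x)$ shows that the composition of a $K$-increasing map and a $K'$-increasing map is $KK'$-increasing.

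\begin{lem}
\label{Queues}
Let $\prec$ be the order in a layout of a graph $G$ with $q$ queues. Let $g$ be a partial injection on $V(G)$ that maps each vertex of its domain to a neighbour. Then $g$ is $2q$-increasing.
\end{lem}

\begin{proof}
Colour $x$ by the queue containing the edge $x\,g(x)$ and by whether $x\prec g(x)$. Suppose that $x\prec y$ have the same colour and $g(y)\prec g(x)$. Then $x\prec y\prec g(y)\prec g(x)$ or $g(y)\prec g(x)\prec x\prec y$. In both cases two edges of one queue nest.
\end{proof}

\subsection{Entropy}

We use Shannon entropy $\HH$ and mutual information $\II$; see \cite{CT06} for their basic properties. Let $X$ be a uniformly random element of $\Z_n$. For a partition $\cA$ of $\Z_n$, let $\cA(x)$ be the part containing $x$, and identify $\cA$ with the random variable $\cA(X)$. The common refinement of $\cA$ and $\cB$ is denoted by $\cA\vee\cB$. Thus
$$\HH(\cB\mid\cA)=\E\log\frac{|\cA(X)|}{|(\cA\vee\cB)(X)|}.$$

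Let $\prec$ be a linear order on $\Z_n$. For $m$ dividing $n$, let $\QQ(m)$ be the partition of $\Z_n$ into sets of $m$ elements that are consecutive in $\prec$. Say that $\prec$ is \defn{$h$-local} if $\HH(\QQ(m)\mid\PP)\leq h$ for every $m$ dividing $n$ and every partition $\PP$ of $\Z_n$ into arcs of length $m$.

The \defn{relative rank} of $x$ with respect to a partition $\cA$ is
$$\rho_\cA(x):=\frac{|\{y\in\cA(x):y\prec x\}|}{|\cA(x)|}.$$
The next lemma says that refining a partition hardly changes relative ranks, provided the refinement carries little information about the order.

\begin{lem}
\label{Rank}
If $\cB$ refines $\cA$ and $m$ divides $n$, then
$$\E|\rho_\cA(X)-\rho_\cB(X)|\leq\sqrt{\II(\cB;\QQ(m)\mid\cA)}+\E\min\{1,m/|\cA(X)|\}.$$
\end{lem}

\begin{proof}
Let $\QQ:=\QQ(m)$. For $x\in\Z_n$, consider the distribution of $\QQ(Y)$ for $Y$ uniform in $\cB(x)$, and its distribution for $Y$ uniform in $\cA(x)$. Let $\tau(x)$ be their total variation distance. The relative entropy of the first with respect to the second has average $\II(\cB;\QQ\mid\cA)$. So $\E\,\tau(X)\leq\sqrt{\II(\cB;\QQ\mid\cA)}$ by the inequalities of Pinsker and Jensen.

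Let $\alpha^-$ be the proportion of $\cA(x)$ lying in parts of $\QQ$ that precede $\QQ(x)$, and let $\alpha^+$ be the proportion lying in these parts or in $\QQ(x)$. Define $\beta^\pm$ in the same way for $\cB(x)$. Then $\rho_\cA(x)\in[\alpha^-,\alpha^+]$ and $\rho_\cB(x)\in[\beta^-,\beta^+]$ and $|\alpha^\pm-\beta^\pm|\leq\tau(x)$. Hence $|\rho_\cA(x)-\rho_\cB(x)|\leq\tau(x)+\alpha^+-\alpha^-$. Finally, $\alpha^+-\alpha^-\leq\min\{1,m/|\cA(x)|\}$.
\end{proof}

\subsection{Reflections}

We use Hoeffding's inequality in the following form: if $Z$ is a sum of $T$ independent random variables with mean 0, each of absolute value at most $\frac{1}{2T}$, then $\Prob(|Z|>\eta)\leq 2e^{-2\eta^2T}$. Subscripts on $\E$ denote uniform averages.

\begin{lem}
\label{Reflections}
There are $s_1,\dots,s_{20d}\in\Z_n$ such that for all $f,f':\Z_n\to\mathbb{R}$, with $c:=\frac12(\E_xf(x)+\E_xf'(x))$,
$$\E_x(f(x)-c)^2+\E_x(f'(x)-c)^2\leq 2\,\E_{i,x}\big(f(x)-f'(s_i-x)\big)^2.$$
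\end{lem}

\begin{proof}
Choose the $s_i$ independently and uniformly. Let $\omega:=e^{2\pi\sqrt{-1}/n}$ and $\lambda(\xi):=\E_i\,\omega^{\xi s_i}$. For $\xi\neq0$, each of the real and imaginary parts of $\lambda(\xi)$ exceeds $\frac13$ in absolute value with probability at most $2e^{-20d/18}$. Since $4ne^{-20d/18}<1$, we may fix the $s_i$ so that $|\lambda(\xi)|\leq\frac12$ for every $\xi\neq0$.

Let $f,f'$ have means $\mu,\mu'$, and let $v$ be the sum of their variances. In terms of Fourier coefficients,
$$\big|\E_{i,x}(f(x)-\mu)(f'(s_i-x)-\mu')\big|=\Big|\sum_{\xi\neq0}\hat f(\xi)\hat f'(\xi)\lambda(\xi)\Big|\leq\frac v4 .$$
So the right-hand side in the lemma is at least $v+2(\mu-\mu')^2$. The left-hand side equals $v+\frac12(\mu-\mu')^2$.
\end{proof}

Fix such $s_1,\dots,s_{20d}$, and call the maps $x\mapsto s_i-x$ on $\Z_n$ the \defn{chosen reflections}.

\subsection{Key Lemma}

The following lemma is the source of our lower bound. The idea is that a colouring with few colours is almost invisible at most scales. At such a scale, the chosen reflections preserve relative ranks inside arcs. By expansion, the relative rank of a point is then essentially a symmetric function of its position in the arc, and no order behaves like this.

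\begin{lem}
\label{Key}
Let $h$ be a positive integer. If $\Z_n$ has an $h$-local order for which every chosen reflection is $2^h$-increasing, then $d\leq10^{37}h^3$.
\end{lem}

\begin{proof}
Let $\prec$ be such an order, and suppose that $d>10^{37}h^3$. Let
$$A:=10^{12},\qquad W:=Ah,\qquad B:=2^W.$$
Then $B^t$ divides $n$ for $0\leq t\leq W^2+W$. For such $t$, let $\QQ_t:=\QQ(B^t)$. For $\theta\in\Z_n$, let $\PP_t^\theta$ be the partition into the arcs $\theta+kB^t+[B^t]$. Both sequences of partitions get coarser as $t$ grows. A pair $(t,j)$ is \defn{admissible} if
$$t\in\{1+r(W+1):r\in[W]\}\quad\text{and}\quad j\in\{t+1,\dots,t+W\}.$$
For an arc $J$ and $x\in J$, let $F_j(x,J)$ be the proportion of $J\cap\QQ_j(x)$ that precedes $x$. Note that if $\theta$ is uniform and independent of $X$, then $\PP^\theta_t(X)$ is a uniform arc of length $B^t$, and $X$ is uniform in this arc.

\medskip\noindent\textbf{Step 1: Parts are large.}
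Let $(t,j)$ be admissible and $\cA:=\PP_t^\theta\vee\QQ_j$. The variable $z:=\log(B^t/|\cA(X)|)$ is non-negative, and its mean is $\HH(\QQ_j\mid\PP^\theta_t)\leq\HH(\QQ_t\mid\PP^\theta_t)\leq h$. By convexity, $\min\{1,2^{z-W}\}\leq2^{-W}+z/W$. Hence
\begin{equation}
\label{Large}
\E\min\{1,B^{t-1}/|\cA(X)|\}\leq 2^{-W}+h/W\leq 2/A.
\end{equation}

\noindent\textbf{Step 2: Reflections preserve relative ranks.}
Let $g$ be a chosen reflection. We claim that
\begin{equation}
\label{Preserve}
\E\,|F_j(x,J)-F_j(g(x),g(J))|\leq4/\sqrt A,
\end{equation}
where $(t,j)$ is a uniform admissible pair, $J$ is a uniform arc of length $B^t$, and $x$ is uniform in $J$.

Fix $\theta$ and write $\PP_t:=\PP_t^\theta$. Define $x\prec'y$ if $g(x)\prec g(y)$, and let $\QQ'_t$ and $\rho'$ be the analogues of $\QQ_t$ and $\rho$ for $\prec'$. Since $g$ maps arcs to arcs, $\prec'$ is $h$-local. By assumption, there is a partition $\chi$ of $\Z_n$ into at most $2^h$ classes, on each of which $\prec$ and $\prec'$ agree. For admissible $(t,j)$, let
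$$\cA:=\PP_t\vee\QQ_j,\qquad\cA':=\PP_t\vee\QQ'_j,\qquad\cB:=\cA\vee\cA'\vee\chi.$$
For $J=\PP_t(x)$ we have $F_j(x,J)=\rho_\cA(x)$ and $F_j(g(x),g(J))=\rho'_{\cA'}(x)$. Also $\rho_\cB=\rho'_\cB$. The two orders play symmetric roles, so it suffices to show that $\E|\rho_\cA(X)-\rho_\cB(X)|$ has average at most $2/\sqrt A$ over admissible pairs.

By the chain rule,
\begin{equation}
\label{ThreeTerms}
\II(\cB;\QQ_{t-1}\mid\cA)\leq\II(\chi;\QQ_{t-1}\mid\cA)+\HH(\QQ_{j-1}\mid\cA)+\HH(\QQ_j'\mid\QQ_{j-1}\vee\chi).
\end{equation}
We show that each term on the right has average at most $1/A$.

Let $a(t):=\HH(\chi\mid\PP_t\vee\QQ_t)$. This is non-decreasing in $t$ and lies in $[0,h]$. The first term equals
$$\HH(\chi\mid\PP_t\vee\QQ_j)-\HH(\chi\mid\PP_t\vee\QQ_{t-1})\leq a(t+W)-a(t-1).$$
Summed over the $W$ values of $t$, these bounds telescope to at most $h$. So the average is at most $h/W=1/A$.

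The second term equals $\HH(\QQ_{j-1}\mid\PP_t)-\HH(\QQ_j\mid\PP_t)$. For fixed $t$, its sum over the $W$ values of $j$ is at most $\HH(\QQ_t\mid\PP_t)\leq h$. Again the average is at most $1/A$.

For the third term, say a part $C$ of $\QQ_{j-1}\vee\chi$ meets $k_C$ parts of $\QQ'_j$. Within one class of $\chi$, both $\QQ_{j-1}$ and $\QQ'_j$ cut the same order into intervals, and $\QQ'_j$ makes fewer than $n/B^j$ cuts. So $\sum_C(k_C-1)\leq2^hn/B^j$. Since $|C|\leq B^{j-1}$ and $\log k_C\leq k_C-1$, the third term is at most $\sum_C\frac{|C|}{n}\log k_C\leq2^h/B\leq1/A$.

By Lemma~\ref{Rank} with $m=B^{t-1}$, together with \eqref{Large}, \eqref{ThreeTerms} and Jensen's inequality, the average of $\E|\rho_\cA(X)-\rho_\cB(X)|$ is at most $\sqrt{3/A}+2/A\leq2/\sqrt A$. Averaging over $\theta$ gives \eqref{Preserve}.

\medskip\noindent\textbf{Step 3: Relative rank depends only on position.}
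Average \eqref{Preserve} over the chosen reflections, and fix an admissible pair $(t,j)$ for which this average is at most $4/\sqrt A$. Let $\ell:=B^t$ and $F:=F_j$. For $u\in[\ell]$, let $\bar u:=\ell-1-u$ and $f_u(x):=F(x,\,x-u+[\ell])$. If $x$ has position $u$ in $J$, then $s_i-x$ has position $\bar u$ in $s_i-J$. Since $F$ takes values in $[0,1]$,
$$\E_{u,i,x}\big(f_u(x)-f_{\bar u}(s_i-x)\big)^2\leq4/\sqrt A.$$
Let $c(u):=\frac12(\E_xf_u(x)+\E_xf_{\bar u}(x))$, so that $c(u)=c(\bar u)$. Write $c(x,J):=c(u)$ if $x$ has position $u$ in $J$. Applying Lemma~\ref{Reflections} to $f_u,f_{\bar u}$ and averaging over $u$ gives
\begin{equation}
\label{Position}
\E\,\big(F(x,J)-c(x,J)\big)^2\leq4/\sqrt A,
\end{equation}
where $J$ is a uniform arc of length $\ell$ and $x$ is uniform in $J$.

\medskip\noindent\textbf{Step 4: The contradiction.}
A \defn{triple} $(J,x,y)$ consists of an arc $J$ of length $\ell$ and elements $x,y\in J$ with $\QQ_j(x)=\QQ_j(y)$. It is \defn{good} if either $x\prec y$ and $c(x,J)<c(y,J)$, or $y\prec x$ and $c(y,J)<c(x,J)$. Otherwise it is \defn{bad}. Choose $J$ uniformly, then $x$ uniformly in $J$, and then $y$ uniformly in $S:=J\cap\QQ_j(x)$. The pairs $(J,x)$ and $(J,y)$ have the same distribution. Let $\beta$ be the probability that the triple is bad.

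Let $\delta:=\frac1{100}$. The triple is good if
$$|F(x,J)-c(x,J)|<\delta,\qquad|F(y,J)-c(y,J)|<\delta,\qquad|F(x,J)-F(y,J)|\geq2\delta.$$
By \eqref{Position}, each of the first two conditions fails with probability at most $4/(\delta^2\sqrt A)=0.04$. Given $J$ and $x$, the value $F(y,J)$ is uniform on $\{k/|S|:k\in[|S|]\}$. So the third condition fails with probability at most $4\delta+\E(1/|S|)$, which is at most $0.04+2/A$ by \eqref{Large}. Thus $\beta<\frac16$.

On the other hand, for a triple $\pi=(J,x,y)$, let $J^*:=x+y-J$ and $\pi^*:=(J^*,x,y)$. This is an involution on triples. Since $c(u)=c(\bar u)$, we have $c(x,J^*)=c(y,J)$ and $c(y,J^*)=c(x,J)$. So at least one of $\pi,\pi^*$ is bad. The probability of $\pi$ is $1/(n\ell|J\cap C|)$, where $C:=\QQ_j(x)$. Let $\hat J$ be the arc of length $3\ell$ with $J$ as its middle third. Then $J\cup J^*\subseteq\hat J$, so both $\pi$ and $\pi^*$ have probability at least $1/(n\ell|\hat J\cap C|)$. Summing over $\pi$ and using the Cauchy--Schwarz inequality,
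$$2\beta\geq\frac1{n\ell}\sum_J\ \sum_{C\in\QQ_j,\ C\cap J\neq\emptyset}\frac{|J\cap C|^2}{|\hat J\cap C|}\geq\frac1{n\ell}\sum_J\frac{|J|^2}{|\hat J|}=\frac13.$$
This contradicts $\beta<\frac16$.
\end{proof}

\section{Bounded Degree}
\label{Degree}

To apply Lemma~\ref{Key}, we must force the vertex order to be local. Some condition of this kind has to be imposed separately, since the chosen reflections only involve the group structure of $\Z_n$, whose automorphisms destroy arcs. Adding a star on each arc of each dyadic partition would force locality, but creates vertices of large degree. This section replaces the stars by $d^8$ increasing maps, and then reduces the degree to 3.

\subsection{Random Shifts}
\label{Shifts}

Let $M:=d^8$ and $L:=\lceil\log(4d^2)\rceil$, so that $4d^2\leq2^L<8d^2$. A \defn{level} is an integer $j\in\{0,\dots,d-L\}$. The \defn{$j$-blocks} are the sets $\alpha2^{j+L}+[2^{j+L}]$ that partition $[n]$. Let $D$ be the set of $x\in[n]$ such that, for each level $j$, the element $x$ is not among the last $2^{j+1}$ elements of its $j$-block. Then
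$$n-|D|\leq d\,2^{1-L}n\leq n/(2d).$$

Suppose that a bit $\sigma_{i,j}(x)\in\{0,1\}$ is given for each $i\in\{1,\dots,M\}$, each level $j$ and each $x\in[n]$, where $\sigma_{i,j}$ is constant on each $j$-block. For $0\leq j\leq d-L+1$ and $x\in[n]$, define the integer
$$g_{i,j}(x):=x+\sum_{k=j}^{d-L}2^k\sigma_{i,k}(x).$$
The \defn{shifts} $g_1,\dots,g_M$ are the restrictions of $g_{1,0},\dots,g_{M,0}$ to $D$.

\begin{lem}
\label{Increasing}
For all $i,j$ and all $u\in[2^j]$, the map $x\mapsto g_{i,j}(x)+u$ is a strictly increasing map from $D$ to $[n]$. In particular, so is each shift.
\end{lem}

\begin{proof}
The map adds less than $2^{d-L+1}$ to $x$, and $D$ avoids the last $2^{d-L+1}$ elements of $[n]$. So the image lies in $[n]$. Let $x<y$ be in $D$. If $x$ and $y$ share a $k$-block for every level $k\geq j$, then the same amount is added to both. Otherwise, let $k$ be the largest level at which they lie in different blocks. Then $y-x>2^{k+1}$ since $x\in D$, while the amounts added differ by less than $2^{k+1}$.
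\end{proof}

A \defn{labelling} is a function $\phi:[n]\to[n^2]$, and a \defn{relation} is a subset of $[n^2]\times[n^2]$. For a labelling $\phi$, a relation $R$ and $0\leq j\leq d-L+1$, let
$$p_j(\phi,R):=\Prob\Big(X\in D\ \text{ and }\ \big(\phi(X),\,\phi(g_{I,j}(X)+U)\big)\in R\Big),$$
where $X\in[n]$, $I\in\{1,\dots,M\}$ and $U\in[2^j]$ are uniform and independent. Thus $p_0$ tests the shifts themselves, while $p_j$ replaces their lowest $j$ bits by fresh random bits. The next lemma says that the test cannot detect this change, even when the labelling is chosen after the shifts.

\begin{lem}
\label{Hybrid}
For each level $j$, let $\RR_j$ be a set of at most $2^{dn/2^j}$ relations. Then the bits $\sigma_{i,j}$ can be chosen so that for every level $j$, every $R\in\RR_j$ and every labelling $\phi$,
$$|p_j(\phi,R)-p_{j+1}(\phi,R)|\leq\frac1{2d^2}.$$
\end{lem}

\begin{proof}
Choose the bits uniformly and independently, one for each $i$, each level $j$ and each $j$-block. Fix a level $j$, and condition on all bits at levels above $j$. Let $\nu:=n/2^j$. For $x\in D$ and $u\in[2^j]$, let $y:=g_{i,j+1}(x)+u$ and
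$$\gamma(i,x,u):=\mathbf 1_R\big(\phi(x),\phi(y+2^j)\big)-\mathbf 1_R\big(\phi(x),\phi(y)\big).$$
Both $p_j$ and $p_{j+1}$ test either $y$ or $y+2^j$. The first decides using $\sigma_{i,j}(x)$, and the second using a fair coin. So $p_j(\phi,R)-p_{j+1}(\phi,R)$ is the average, over $u,v\in[2^j]$, of
$$Z_{u,v}(\phi,R):=\frac1{M\nu}\sum_{i=1}^M\ \sum_{x\in D,\ x\equiv v\ (\mathrm{mod}\ 2^j)}\big(\sigma_{i,j}(x)-\tfrac12\big)\,\gamma(i,x,u).$$

Fix $u,v,\phi,R$, and group the terms by $i$ and by the $j$-block of $x$. This expresses $Z_{u,v}(\phi,R)$ as a sum of $T:=M\nu/2^L$ independent variables with mean 0, each of absolute value at most $\frac1{2T}$. Since $T\geq d^6\nu/8$, Hoeffding's inequality gives
$$\Prob\Big(|Z_{u,v}(\phi,R)|>\frac1{2d^2}\Big)\leq2e^{-d^2\nu/16}.$$

The crucial point is that $y$ and $y+2^j$ are both congruent to $u+v$ modulo $2^j$. Hence $Z_{u,v}(\phi,R)$ depends only on the values of $\phi$ on two residue classes, which contain at most $2\nu$ elements. The number of choices for $u$, $v$, these values, and $R$ is at most
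$$n^2\cdot(n^2)^{2\nu}\cdot2^{d\nu}\leq2^{7d\nu}.$$
So the conclusion fails at level $j$ with probability at most $2^{7d\nu+1}e^{-d^2\nu/16}<1/d$, since $d\geq200$ and $\nu\geq1$. There are at most $d$ levels, so some choice of bits works for all of them.
\end{proof}

\subsection{Forcing Locality}

\begin{lem}
\label{Local}
The shifts $g_1,\dots,g_M$ can be chosen so that, for every positive integer $K$, every order on $[n]$ for which all the shifts are $K$-increasing is $(2\log(KM)+10)$-local.
\end{lem}

\begin{proof}
Let $\RR_j$ consist of all subsets of $[n]\times[n]$ with at most $n/(3\cdot2^j)$ elements. Then $|\RR_j|\leq(n^2+1)^{n/(3\cdot2^j)}\leq2^{dn/2^j}$. Choose the bits by Lemma~\ref{Hybrid}.

Let $\prec$ be an order for which all the shifts are $K$-increasing. Let $\PP$ be a partition into arcs of length $2^a$, and let $w:=\lceil\log(6KM)\rceil$. If $a\leq w$ then $\HH(\QQ(2^a)\mid\PP)\leq a\leq w$, and we are done. Otherwise let $j:=a-w$. Note that $j\leq d-L$ since $w\geq L$.

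Number the parts of $\QQ(2^a)$ in order, and let $\phi(x)\in[n/2^a]$ be the number of the part containing $x$. Let
$$R:=\{(\phi(x),\phi(g_i(x))):x\in D,\ 1\leq i\leq M\}.$$
As $x$ runs through a colour class for $g_i$ in the order $\prec$, both $\phi(x)$ and $\phi(g_i(x))$ are non-decreasing. So each colour class contributes fewer than $2n/2^a$ pairs, and
$$|R|\leq2KMn/2^a\leq n/(3\cdot2^j).$$
Thus $R\in\RR_k$ for all $k<j$. Since $p_0(\phi,R)=|D|/n\geq1-\frac1{2d}$, Lemma~\ref{Hybrid} gives $p_j(\phi,R)\geq1-\frac1d$.

Let $X,I,U$ be as in the definition of $p_j$, and let $Y:=(g_{I,j}(X)+U)\bmod n$. Let $\mathcal E$ be the event that $X\in D$ and $(\phi(X),\phi(Y))\in R$, so $\Prob(\mathcal E)\geq1-\frac1d$. Let $\deg(\lambda)$ be the number of pairs in $R$ with second coordinate $\lambda$. By Lemma~\ref{Increasing}, $\Prob(X\in D,\,Y=y)\leq1/n$ for each $y$. Hence
$$\E\big(\deg(\phi(Y))\,\mathbf 1_{\mathcal E}\big)\leq|R|\,2^a/n\leq2KM,$$
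and so $\E(\deg(\phi(Y))\mid\mathcal E)\leq4KM$. Conditioning on whether $\mathcal E$ occurs, and using Jensen's inequality,
\begin{equation}
\label{Reverse}
\HH(\phi(X)\mid\phi(Y))\leq1+\tfrac1d\cdot d+\log(4KM)=\log(KM)+4.
\end{equation}

Let $X':=\lfloor X/2^j\rfloor$ and $S:=X+U$. Then $Y$ is determined by $(X',S,I)$, and $I$ is independent of $(X,U)$. So
$$\HH(\phi(X)\mid X',S)=\HH(\phi(X)\mid X',S,I)\leq\HH(\phi(X)\mid\phi(Y)).$$
Given $X'$, the variable $S$ takes fewer than $2^{j+1}$ values, and given $X$ it is uniform on $2^j$ values. So $\II(\phi(X);S\mid X')\leq\II(X;S\mid X')\leq1$. With \eqref{Reverse}, this gives $\HH(\phi(X)\mid X')\leq\log(KM)+5$. Finally, $X'$ takes at most $2^w+1$ values on each arc of $\PP$. Therefore
$$\HH(\QQ(2^a)\mid\PP)\leq\HH(X'\mid\PP)+\HH(\phi(X)\mid X')\leq w+1+\log(KM)+5\leq2\log(KM)+10.\qedhere$$
\end{proof}

\subsection{Three Stacks}
\label{Stacks}

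We now encode a list of maps in a graph. Let $f_1,\dots,f_m$ be partial injections on $[n]$ with $m\geq2$, each of which is designated as increasing or decreasing and is monotone in that direction for the natural order.

Take a rooted tree of height $\lceil\log m\rceil$ with leaves $z_1,\dots,z_m$, in which each non-leaf node has two children. Call its root $r$. Attach to each $z_i$ a path with three new nodes if $f_i$ is increasing, and with two new nodes if $f_i$ is decreasing. Let $w_i$ be the far end of this path, and let $T$ be the resulting tree. Let $\Gamma$ be obtained from $T$ by adding the edges $w_iz_i$. Define $G(f_1,\dots,f_m)$ to have vertex set $[n]\times V(\Gamma)$ and the following edges:
\begin{itemize}
\item $(x,z)(x,z')$ for each $x\in[n]$ and $zz'\in E(T)$;
\item $(x,w_i)(f_i(x),z_i)$ for each $i$ and each $x$ in the domain of $f_i$.
\end{itemize}
This graph has at most $5mn$ vertices, none of which is isolated. For $x$ in the domain of $f_i$, the \defn{route} of $(i,x)$ is the walk that goes from $(x,r)$ down $T$ to $(x,w_i)$, steps to $(f_i(x),z_i)$, and goes up $T$ to $(f_i(x),r)$. Its length is at most $2\lceil\log m\rceil+4$.

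\begin{lem}
\label{Gadget}
The graph $G:=G(f_1,\dots,f_m)$ has the following properties.
\begin{enumerate}
\item[\textup{(a)}] $G$ has maximum degree at most $3$ and stack-number at most $3$.
\item[\textup{(b)}] If every $f_i$ is increasing, then $G$ has queue-number at most $6$.
\item[\textup{(c)}] If $G$ has queue-number $q$, then $[n]$ has an order for which every $f_i$ is $(2q)^{2\lceil\log m\rceil+4}$-increasing.
\end{enumerate}
\end{lem}

\begin{proof}
The edges of $G$ lying over one edge of $\Gamma$ form a matching, and $\Gamma$ has maximum degree 3. So $G$ has maximum degree at most 3. The graph $\Gamma$ has a proper 3-edge-colouring: colour the original binary tree greedily from the root, and extend the colouring around each pendant cycle of length 3 or 4. Give each edge of $G$ the colour of the edge below it.

For (a), list the nodes of $\Gamma$ in a depth-first preorder of $T$. No two edges of $\Gamma$ cross. Replace each node $z$ by $[n]\times\{z\}$, in ascending order if $z$ has even depth in $T$ and in descending order otherwise. The depths of $w_i$ and $z_i$ differ by 3 if $f_i$ is increasing, and by 2 if $f_i$ is decreasing. So the matching over each edge of $\Gamma$ reverses the order, and its edges do not cross. Distinct edges of $\Gamma$ with the same colour have four distinct ends and do not cross, so the edges over them do not cross either. Thus each colour class is a stack.

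For (b), the graph $\Gamma$ is outerplanar, so it has a layout with two queues~\cite{HLR92}. Replace each node $z$ in this layout by $[n]\times\{z\}$ in ascending order. The matching over each edge of $\Gamma$ now preserves the order, so its edges do not nest. As before, the edges over all the edges of $\Gamma$ with a given colour in a given queue form a queue.

For (c), take a layout of $G$ with $q$ queues, and order $[n]$ as $[n]\times\{r\}$ is ordered. For fixed $i$, each step of the routes of the pairs $(i,x)$ is a partial injection on $V(G)$ that maps vertices to neighbours. It is $2q$-increasing by Lemma~\ref{Queues}. The composition of these steps is $(x,r)\mapsto(f_i(x),r)$.
\end{proof}

All the ingredients of the main result are now in place.

\begin{thm}
\label{Main}
There is a constant $c>0$ such that for all sufficiently large $N$, there is an $N$-vertex graph with maximum degree $3$, stack-number $3$, and queue-number at least
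$$2^{\,c(\log N)^{1/3}/\log\log N}.$$
\end{thm}

\begin{proof}
Let $d$ be the largest integer with $10d^82^d\leq N$, so $d=(1-o(1))\log N$. Each chosen reflection is the union of two decreasing partial injections, with domains $\{0,\dots,s_i\}$ and $\{s_i+1,\dots,n-1\}$. Let $f_1,\dots,f_m$ consist of these $40d$ maps and the $M$ shifts from Lemma~\ref{Local}. Then $m\leq2d^8$, so $G:=G(f_1,\dots,f_m)$ has at most $N$ vertices. By Lemma~\ref{Gadget}(a), its maximum degree and stack-number are at most 3.

Let $q$ be the queue-number of $G$, and let $K:=2(2q)^{2\lceil\log m\rceil+4}$. By Lemma~\ref{Gadget}(c), there is an order on $[n]$ for which all the shifts and all the chosen reflections are $K$-increasing. By Lemma~\ref{Local}, this order is $h$-local for
$$h:=\lceil2\log(KM)+10\rceil=O(\log d\cdot\log 2q).$$
Since $K\leq2^h$, Lemma~\ref{Key} gives $d\leq10^{37}h^3$. Hence $\log 2q=\Omega(d^{1/3}/\log d)$.

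Planar graphs have bounded queue-number~\cite{DJMMUW20}, so $G$ is non-planar for large $N$. Its maximum degree and stack-number therefore equal 3. Add isolated vertices to reach $N$ vertices.
\end{proof}

Bonnet, Geniet, Kim, Thomass\'e and Watrigant~\cite{BGKTW22} proved that graphs of bounded stack-number or bounded queue-number have bounded twin-width. It was asked in \cite{DEHMW22} whether, for sparse graphs, bounded twin-width coincides with bounded queue-number. Theorem~\ref{Main} shows that it does not, even in bounded degree.

\begin{cor}
\label{TwinWidth}
There is a class of graphs with maximum degree $3$, bounded twin-width, and unbounded queue-number.
\end{cor}

Alam, Bekos, Gronemann, Kaufmann and Pupyrev~\cite{ABGKP22} asked the analogous question for layouts that use both stacks and queues. By \cite{DW05}, every graph $G$ with stack-number 3 has a subdivision $G'$, with at most 8 division vertices per edge, that has a layout with one stack and one queue. Hickingbotham and Wood~\cite{HW24} proved that an $r$-shallow minor of a graph with queue-number $q$ has queue-number at most $(2r+1)(2q)^{2r+1}$. Since $G$ is a 4-shallow minor of $G'$, Theorem~\ref{Main} gives the following.

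\begin{cor}
\label{Mixed}
Graphs with maximum degree $3$ that have a layout with one stack and one queue have unbounded queue-number.
\end{cor}

\subsection{Universal Graphs}

Another use of product structure is the construction of sparse universal graphs. Esperet, Joret and Morin~\cite{EJM23} proved that, for any class with product structure, some graph with $N\cdot2^{O(\sqrt{\log N\log\log N})}$ edges contains every $N$-vertex graph of the class as a subgraph. For planar graphs of bounded degree, Capalbo~\cite{Capalbo02} showed that $O(N)$ edges suffice. Lemma~\ref{Hybrid} implies that such bounds fail if we only assume that degree, stack-number and queue-number are all bounded.

\begin{thm}
\label{Universal}
If a graph $H$ contains as a subgraph every $N$-vertex graph with maximum degree at most $3$, stack-number at most $3$ and queue-number at most $6$, then $H$ has $N^{1+\Omega(1/\log\log N)}$ edges.
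\end{thm}

\begin{proof}
Choose $d$ as in the proof of Theorem~\ref{Main}, so $N=n\cdot2^{O(\log d)}$. Let $e:=|E(H)|$. We may assume that $e\leq n^2/2$. After deleting isolated vertices, we may also assume that $V(H)\subseteq[n^2]$.

Call a vertex of $H$ \defn{heavy} if its degree exceeds $\Delta:=32e/n$. At most $n/16$ vertices are heavy. Let $\ell:=2\lceil\log M\rceil+4$. Let $R$ be the set of pairs of vertices of $H$ joined by a walk of length at most $\ell$ with no heavy vertex. Each vertex is the first coordinate of at most $(\Delta+1)^\ell$ pairs in $R$.

Choose the shifts by Lemma~\ref{Hybrid} with $\RR_j:=\{R\}$ for every level $j$. By Lemma~\ref{Gadget}(a) and (b), $H$ contains a copy of $G(g_1,\dots,g_M)$. Let $\phi(x)$ be the vertex of $H$ corresponding to $(x,r)$. Every vertex on the route of $(i,x)$ has first coordinate $x$ or $g_i(x)$. So for each $i$, at most $n/8$ of these routes meet a heavy vertex, and $p_0(\phi,R)\geq1-\frac1{2d}-\frac18$.

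Let $j:=d-L+1$. Lemma~\ref{Hybrid} gives $p_j(\phi,R)\geq\frac12$. On the other hand, $\phi$ is injective, so $p_j(\phi,R)\leq(\Delta+1)^\ell/2^j$. Thus $\Delta+1\geq2^{(d-L)/\ell}=2^{\Omega(d/\log d)}$, and $e=n\Delta/32=N^{1+\Omega(1/\log\log N)}$.
\end{proof}

\section{Open Problems}

The bounds in Theorems~\ref{Main} and~\ref{Universal} both fall short of a polynomial gap. Are there $N$-vertex graphs with maximum degree 3, stack-number 3 and queue-number $N^{\Omega(1)}$? Can the bound in Theorem~\ref{Universal} be raised to $N^{1+\Omega(1)}$?

Our proof depends on expansion, so it says nothing about graphs with small separators. Does every hereditary class of bounded degree with separators of size $O(N^{1-\varepsilon})$, for some fixed $\varepsilon>0$, have bounded queue-number?

\begin{thebibliography}{99}
\small
\setlength{\itemsep}{0pt}

\bibitem{ABGKP22} J.~M. Alam, M.~A. Bekos, M.~Gronemann, M.~Kaufmann and S.~Pupyrev. The mixed page number of graphs. \emph{Theoret. Comput. Sci.} 931, 2022. arXiv:2107.04993.

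\bibitem{AR94} N.~Alon and Y.~Roichman. Random Cayley graphs and expanders. \emph{Random Structures Algorithms} 5, 1994.

\bibitem{Bekos19} M.~A. Bekos, H.~F\"orster, M.~Gronemann, T.~Mchedlidze, F.~Montecchiani, C.~Raftopoulou and T.~Ueckerdt. Planar graphs of bounded degree have bounded queue number. \emph{SIAM J. Comput.} 48, 2019.

\bibitem{BL06} Y.~Bilu and N.~Linial. Lifts, discrepancy and nearly optimal spectral gap. \emph{Combinatorica} 26, 2006.

\bibitem{Blankenship03} R.~Blankenship. \emph{Book embeddings of graphs}. Ph.D. thesis, Louisiana State University, 2003.

\bibitem{BGKTW22} \'E.~Bonnet, C.~Geniet, E.~J. Kim, S.~Thomass\'e and R.~Watrigant. Twin-width II: small classes. \emph{Comb. Theory} 2, 2022. arXiv:2006.09877.

\bibitem{Capalbo02} M.~Capalbo. Small universal graphs for bounded-degree planar graphs. \emph{Combinatorica} 22, 2002.

\bibitem{CT06} T.~M. Cover and J.~A. Thomas. \emph{Elements of Information Theory}. Wiley, second edition, 2006.

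\bibitem{DEHMW22} V.~Dujmovi\'c, D.~Eppstein, R.~Hickingbotham, P.~Morin and D.~R. Wood. Stack-number is not bounded by queue-number. \emph{Combinatorica} 42, 2022. arXiv:2011.04195.

\bibitem{DEMWW22} V.~Dujmovi\'c, L.~Esperet, P.~Morin, B.~Walczak and D.~R. Wood. Clustered 3-colouring graphs of bounded degree. \emph{Combin. Probab. Comput.} 31, 2022. arXiv:2002.11721.

\bibitem{DHMW26} V.~Dujmovi\'c, R.~Hickingbotham, P.~Morin and D.~R. Wood. Treewidth 3 in the product structure theorem for bounded degree graphs in minor-closed classes. arXiv:2611.24544, 2026.

\bibitem{DJMMUW20} V.~Dujmovi\'c, G.~Joret, P.~Micek, P.~Morin, T.~Ueckerdt and D.~R. Wood. Planar graphs have bounded queue-number. \emph{J. ACM} 67, 2020.

\bibitem{DMW05} V.~Dujmovi\'c, P.~Morin and D.~R. Wood. Layout of graphs with bounded tree-width. \emph{SIAM J. Comput.} 34, 2005.

\bibitem{DSW16} V.~Dujmovi\'c, A.~Sidiropoulos and D.~R. Wood. Layouts of expander graphs. \emph{Chicago J. Theoret. Comput. Sci.}, 2016.

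\bibitem{DW05} V.~Dujmovi\'c and D.~R. Wood. Stacks, queues and tracks: layouts of graph subdivisions. \emph{Discrete Math. Theor. Comput. Sci.} 7:155--202, 2005.

\bibitem{EHMNSW24} D.~Eppstein, R.~Hickingbotham, L.~Merker, S.~Norin, M.~T. Seweryn and D.~R. Wood. Three-dimensional graph products with unbounded stack-number. \emph{Discrete Comput. Geom.} 71, 2024. arXiv:2202.05327.

\bibitem{EJM23} L.~Esperet, G.~Joret and P.~Morin. Sparse universal graphs for planarity. \emph{J. London Math. Soc.} 108, 2023.

\bibitem{HLR92} L.~S. Heath, F.~T. Leighton and A.~L. Rosenberg. Comparing queues and stacks as mechanisms for laying out graphs. \emph{SIAM J. Discrete Math.} 5, 1992.

\bibitem{HR92} L.~S. Heath and A.~L. Rosenberg. Laying out graphs using queues. \emph{SIAM J. Comput.} 21, 1992.

\bibitem{HW24} R.~Hickingbotham and D.~R. Wood. Shallow minors, graph products, and beyond-planar graphs. \emph{SIAM J. Discrete Math.} 38, 2024.

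\bibitem{HS12} M.~Hochman and P.~Shmerkin. Local entropy averages and projections of fractal measures. \emph{Ann. of Math.} 175, 2012.

\bibitem{KKPU25} J.~Katheder, M.~Kaufmann, S.~Pupyrev and T.~Ueckerdt. Transforming stacks into queues: mixed and separated layouts of graphs. In \emph{Proc. STACS}, 2025. arXiv:2409.17776.

\bibitem{Pupyrev26} S.~Pupyrev. Tripod reordering: a 33-queue layout of planar graphs. arXiv:2611.14817, 2026.

\bibitem{Wood08} D.~R. Wood. Bounded-degree graphs have arbitrarily large queue-number. \emph{Discrete Math. Theor. Comput. Sci.} 10, 2008.

\end{thebibliography}
\end{document}
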